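\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{prob}[lemma]{Problem}
\newtheorem{fact}[lemma]{Fact}

\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\seq}{\subseteq}

\begin{document}

\title[Indecomposable projective modules over domains]{Indecomposable
projective modules of infinite rank over commutative domains}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that over every field there is a unique factorization domain
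with an indecomposable projective module of infinite rank. In
particular, a projective module over a commutative domain need not be
a direct sum of finitely generated modules.
\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Kaplansky \cite{Kap}, projective modules split into
countably generated pieces. Whether they split further, into finitely
generated pieces, depends on the ring (see McGovern, Puninski and
Rothmaler \cite{MPR}). The classical obstruction is an idempotent
ideal. For example, the continuous functions on $[0,1]$ that vanish
near $0$ form an idempotent ideal which is projective and
indecomposable, but not finitely generated. In the noncommutative case
Whitehead \cite{Whi} realized every idempotent ideal of a noetherian
ring as the trace of a projective module, and Akasaki \cite{Aka}
applied this to integral group rings of finite non-soluble groups.

Over a commutative domain this obstruction disappears, because the
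trace of a nonzero projective module is the whole ring, and the known
results point the other way. Bass \cite{Bass} proved that non-finitely
generated projective modules over a noetherian domain are free, and
Hinohara \cite{Hin} extended this to domains with noetherian maximal
spectrum. Over a Pr\"ufer domain every projective module is a direct
sum of finitely generated ideals \cite{Kap}.

Little is known about arbitrary domains. We refer to the problems in
Fuchs and Salce \cite[p.~246]{F-S}, and to the recent paper of
\'Alvarez, Herbera and P\v{r}\'{\i}hoda \cite[\S 4]{AHP}, where the basic
questions in this area are reported to be still open. In particular,
as far as we know, it has not been decided whether every projective
module over a domain is a direct sum of finitely generated modules, or
even whether every indecomposable one is finitely generated.

In this paper we answer both questions in the negative. Namely (see
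Theorem~\ref{main}), for every field $k$ we construct a $k$-algebra $R$
which is a domain and has an indecomposable projective module $P$ of
infinite rank. The ring $R$ is a union of a chain of smooth affine
$k$-algebras. It is a coherent unique factorization domain, and its
finitely presented modules have finite projective dimension.

The module $P$ is glued from a generic diagram
$V_1\to W_1\leftarrow V_2\to W_2\leftarrow\cdots$ of finitely generated
projective modules. Its projectivity (Proposition~\ref{proj}) follows
from the direct limit construction that Whitehead used for idempotent
ideals. To see that $P$ is indecomposable we extend scalars so that it
becomes a direct sum of line bundles. We show that, as far as Chern
classes can tell, an idempotent endomorphism acts on each of these
lines as $0$ or as $1$. If the idempotent is defined over $R$, then
neighbouring lines receive the same value (Proposition~\ref{link}),
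and this forces the idempotent to be trivial.

The idea of forcing sections to vanish by means of Euler classes on an
infinite product is borrowed from the theory of continuous fields and
$C^*$-algebras: see Dixmier and Douady \cite{D-D}, Villadsen \cite{Vil}
and R{\o}rdam \cite{Ror}. The affine substitutes for projective spaces
that we use are due to Jouanolou \cite{Jou}.

In the last section we deduce from Heitmann's splitting theorem
\cite{Hei} that no such example exists in finite Krull dimension. Apart
from this theorem, we need only standard facts on projective modules
and Chow groups, which are recalled as we go.

\section{Projective modules}

From now on all rings are commutative with $1$. The \emph{rank} of a
projective $S$-module $P$ at a prime $\fp$ is the dimension of
$P\otimes_S k(\fp)$ over the residue field $k(\fp)$. A nonzero module
is \emph{indecomposable}, if $0$ and $1$ are its only idempotent
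endomorphisms.

\begin{fact}\cite{Kap}\label{Kap}
Projective modules over local rings are free. Over an arbitrary ring
they are direct sums of countably generated modules.
\end{fact}

Thus a projective module $P$ over a domain has the same rank at all
primes, and this rank is nonzero if $P\neq 0$. If the rank is finite,
then $P$ is finitely generated. Indeed, write $P$ as a direct summand
of a free module. A maximal independent subset of $P$ involves only
finitely many basis elements, and $P$ lies in their span.

The next fact is known as Eilenberg's trick.

\begin{fact}(see \cite{Bass})\label{Eil}
A countably generated projective module with a free direct summand of
infinite rank is free.
\end{fact}

The following criterion is a form of the one behind Whitehead's
construction \cite{Whi}. We include the short proof.

\begin{lemma}\label{limit}
Let $P$ be the direct limit of projective modules $P_n$, $n\geq 1$,
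along maps $f_n\colon P_n\to P_{n+1}$, with canonical maps
$\iota_n\colon P_n\to P$. Suppose that there are maps
$g_n\colon P\to P_{n+1}$ with $g_n\iota_n=f_n$. Then $P$ is projective.
\end{lemma}
\begin{proof}
Put $h_1=g_1$ and $h_n=g_n-f_ng_{n-1}$ for $n\geq 2$. Then
$h_n\iota_{n-1}=f_nf_{n-1}-f_nf_{n-1}=0$, so the $h_n$ define a map
$h\colon P\to\bigoplus_n P_{n+1}$. The sum
$\sum_{i\leq n}\iota_{i+1}h_i=\iota_{n+1}g_n$ is the identity on
$\im\iota_n$. Hence $h$ is a section of the canonical map
$\bigoplus_n P_{n+1}\to P$.
\end{proof}

An \emph{orientation} of a finitely generated projective module $V$ of
constant rank $r$ is a free generator of $\bigwedge^r V$. A direct sum
of two oriented modules is oriented. A map $\theta$ between oriented
$S$-modules of equal rank has a determinant $\det\theta\in S$ and an
adjugate $\theta^{\sharp}$, which satisfies
$\theta^{\sharp}\theta=\det\theta$. Locally both are given by the usual
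formulas in bases compatible with the orientations.

A \emph{zigzag} over $S$ consists of the following data, for all
$j\geq 1$:

1) oriented projective $S$-modules $V_j$ of rank $2$ and $W_j$ of rank
$4$;

2) maps $\theta_j\colon V_j\oplus V_{j+1}\to W_j$, whose determinants
will be denoted by $s_j$;

3) elements $u_j,v_j\in S$ such that $u_js_j+v_js_{j+1}=1$.

The \emph{module of the zigzag} is the quotient $P$ of
$\bigoplus_i V_i\oplus\bigoplus_j W_j$ by the relations
$x=\theta_j(x)$, $x\in V_j\oplus V_{j+1}$. Let $P_n$ be defined in the
same way from $V_1,\dots,V_n$ and the $W_j,\theta_j$ with $j<n$. Then
$P=\varinjlim P_n$, and we keep the notation $f_n$, $\iota_n$ for the
natural maps. These constructions commute with extension of scalars.

\begin{lemma}\label{split}
Let $\Lambda$ be a set of positive integers, no two of them
consecutive, such that $\theta_j$ is invertible for all
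$j\notin\Lambda$. Then
$$
P=\bigoplus_{j\in\Lambda}W_j\ \oplus\bigoplus_{i-1,\,i\notin\Lambda}V_i.
$$
The same holds for $P_n$, with $i\leq n$ and with $\Lambda$ replaced by
$\Lambda\cap[1,n-1]$.
\end{lemma}
\begin{proof}
If $j\notin\Lambda$, the relations given by $\theta_j$ just eliminate
$W_j$. If $j\in\Lambda$, they eliminate $V_j\oplus V_{j+1}$, and the
pairs $\{j,j+1\}$, $j\in\Lambda$, are disjoint.
\end{proof}

\begin{prop}\label{proj}
The module of a zigzag is countably generated and projective, and has
infinite rank at every prime.
\end{prop}
\begin{proof}
Over a local ring one of $s_j$, $s_{j+1}$ is a unit for each $j$, so
Lemma~\ref{split} applies after localization at any prime. Hence
$P\otimes k(\fp)$ is infinite dimensional for every $\fp$, and the
finitely presented modules $P_n$ are projective.

Define $r_n\colon P\to P_n$ as follows. On $V_i$, $i\leq n$, and on
$W_j$, $j<n$, it is $s_n$ times the canonical map. On $W_n$ it is
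$\theta_n^{\sharp}$ followed by the projection onto $V_n$ and the
canonical map $V_n\to P_n$. On all other $V_i$ and $W_j$ it is zero.
Since $\theta_n^{\sharp}\theta_n=s_n$, this respects the relations,
and $r_n\iota_n=s_n$. Then $g_n=u_nf_nr_n+v_nr_{n+1}$ satisfies
$g_n\iota_n=(u_ns_n+v_ns_{n+1})f_n=f_n$, so $P$ is projective by
Lemma~\ref{limit}.
\end{proof}

\section{Chow rings}

Fix a field $k$, of any characteristic. By a \emph{variety} we mean a
smooth integral separated scheme of finite type over $k$. If $Z$ is a
closed subset of a variety $Y$, then $\Ch^r_Z(Y)$ will denote the Chow
group of cycles of dimension $\dim Y-r$ on $Z$, tensored with $\F_3$.
Thus $\Ch^r_{Z\cup Z'}(Y)=\Ch^r_Z(Y)\oplus\Ch^r_{Z'}(Y)$ for disjoint
$Z$ and $Z'$, and $\Ch(Y)=\bigoplus_r\Ch^r_Y(Y)$ is the Chow ring of
$Y$ modulo $3$.

\begin{fact}\cite[Ch.~8 and \S 14.1]{Ful}\label{supp}
1) There are products
$\Ch^r_Z(Y)\times\Ch^{r'}_{Z'}(Y)\to\Ch^{r+r'}_{Z\cap Z'}(Y)$ and, for
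every morphism of varieties $f\colon Y'\to Y$, functorial pull-backs
$\Ch^r_Z(Y)\to\Ch^r_{f^{-1}(Z)}(Y')$. They are compatible with each
other and with enlarging supports.

2) A section $\sigma$ of a vector bundle $E$ of rank $r$ on $Y$, with
zero set $Z$, has a localized top Chern class in $\Ch^r_Z(Y)$, namely
the pull-back along $\sigma$ of the class of the zero section. This
class commutes with pull-backs, and its image in $\Ch(Y)$ is $c_r(E)$.
\end{fact}

\begin{fact}(see \cite[Props.~1.8, 1.9]{Ful} and
\cite[\S 52]{EKM})\label{homot}
Let $Y$ be a variety.

1) If $U$ is a nonempty open subset of an affine space, then
$\Ch(Y)\to\Ch(Y\times U)$ is onto.

2) If $Y'\to Y$ is a torsor under a vector bundle, then
$\Ch(Y)\to\Ch(Y')$ is an isomorphism.
\end{fact}

Let $T(d)$ be the coordinate ring of the variety of idempotent
$d\times d$ matrices of rank $1$, let $p$ be the generic such matrix,
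and put $L=\im p$. The dot product identifies the image of the
transpose $p^{\top}$ with $L^{-1}$. So
$\im\diag(p,p^{\top})=L\oplus L^{-1}$ has a canonical orientation.
Taking images makes $\Spec T(d)$ a torsor under a vector bundle over
$\mathbb{P}^{d-1}$. By Fact~\ref{homot} we obtain
\begin{equation}\label{chow}
\Ch\bigl(\Spec (T(d_1)\otimes_k\dots\otimes_k T(d_n))\bigr)=
\F_3[x_1,\dots,x_n]/(x_1^{d_1},\dots,x_n^{d_n}),
\end{equation}
where $x_j$ is the first Chern class of the module $L$ coming from the
$j$th factor.

We call a $k$-algebra $S$ \emph{admissible}, if it is the union of a
chain $S_1\seq S_2\seq\cdots$ of coordinate rings of affine varieties,
and then we put $\Ch(S)=\varinjlim\Ch(\Spec S_m)$. Since each $S_m$ is
finitely generated, $\Ch(S)$ does not depend on the chain and is
functorial in $S$. Finitely generated projective $S$-modules and maps
between them are defined over some $S_m$, uniquely up to enlarging $m$.

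Let $S$ be admissible and let $e$ be an idempotent endomorphism of an
$S$-module $Q$. A \emph{test pair} for $e$ is a pair $(N,C)$ of
finitely generated projective submodules such that $N$ has rank $1$,
$N\oplus C$ is a direct summand of $Q$, and $eN\seq N\oplus C$.

Given a test pair, let $r$ be the rank of $C$. The restriction of $e$
to $N$ has components $\lambda\in S$ and $\sigma\colon N\to C$. We
regard $\sigma$ as a section of $C\otimes N^{-1}$ and denote the ideal
of its zero scheme by $I$. Modulo $I$ the idempotent $e$ preserves $N$
and acts on it as $\lambda$, so $\lambda^2-\lambda\in I$. All of
$N,C,\lambda,\sigma$, together with this inclusion, descend to some
$S_m$. The zero set of $\sigma$ in $\Spec S_m$ is therefore a disjoint
union of closed sets $Z_0$ and $Z_1$, where $\lambda=\tau$ on $Z_\tau$.
The localized top Chern class of $\sigma$ splits accordingly, and the
images of its two parts in $\Ch(S)$ will be denoted by $a_0(N)$ and
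$a_1(N)$. They have degree $r$ and, by Fact~\ref{supp}, do not depend
on $m$. The module $C$ will always be clear from the context.

\begin{lemma}\label{class}
1) $a_0(N)+a_1(N)=c_r(C\otimes N^{-1})$ and $a_0(N)a_1(N)=0$.

2) The classes $a_\tau(N)$ commute with extension of scalars along any
homomorphism of admissible $k$-algebras.

3) Let $U$ be the affine line or $\GL_d$. The specializations of a test
pair over $S\otimes_k k[U]$ at any two $k$-points of $U$ have the same
classes in $\Ch(S)$.

4) Let $(N_i,C_i)$ be finitely many test pairs for $e$, and let
$\tau\in\{0,1\}$. If $\prod_i a_\tau(N_i)\neq 0$, then there is a prime
$\fp$ of $S$ such that $e-\tau$ vanishes on every $N_i\otimes k(\fp)$.
\end{lemma}
\begin{proof}
Since $Z_0\cap Z_1=\emptyset$, 1) and 2) follow from Fact~\ref{supp}.
By Fact~\ref{homot}, the map $\Ch(S)\to\Ch(S\otimes_k k[U])$ is onto.
Both specializations are left inverse to it, hence they coincide. Thus
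3) follows from 2).

In 4), if there is no such prime, then the ideals
$I_i+(\lambda_i-\tau)$ generate $S$. The same is then true over $S_m$
for large $m$. So the sets $Z_\tau$ belonging to our test pairs have
empty intersection in $\Spec S_m$, and the product is zero by
Fact~\ref{supp}.
\end{proof}

\section{Truncated polynomial rings}

If $\Ch(S)$ were a domain, Lemma~\ref{class} would show that $a_0(N)$ or
$a_1(N)$ is zero. The rings (\ref{chow}) are not domains, but the same
conclusion holds after a further truncation. It is essential that the
truncation does not depend on the number of variables.

Let $X$ be a set of variables. For a function $\nu$ from $X$ to the
positive integers, let $I(\nu)$ be the ideal of $\F_3[X]$ generated by
all $\xi^{\nu(\xi)}$, $\xi\in X$. Cubing a polynomial over $\F_3$
multiplies its exponents by $3$, so $f^3\in I(3\nu)$ implies
$f\in I(\nu)$.

\begin{lemma}\label{rigid}
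Let $z,y_1,\dots,y_r\in X$ be distinct and put
$g=\prod_{i=1}^r(z^2-y_i^2)$. Let $\pi$ be a form of degree $m$ in
which $z^m$ has coefficient $1$. Assume that $\nu(z)>2m+4$, and that
each $\nu(y_i)$ is twice a power of $3$ and is at least $\nu(z)$. If
$a$ and $b$ are forms of degree $m+2r$ such that
$$
a+b\equiv\pi g\quad\text{and}\quad ab\equiv 0 \pmod{I(3\nu+3)},
$$
then $a\in I(\nu)$ or $b\in I(\nu)$.
\end{lemma}
\begin{proof}
Put $g_i=z^2-y_i^2$ and $A=\F_3[X]/I(\nu)$. First we show that each
$g_i$ divides $a$ in $A$. Write $a=g_ia'+\rho_0+\rho_1y_i$, where
$\rho_0$ and $\rho_1$ do not involve $y_i$. We have
$a^3\equiv a^2\pi g$ modulo $I(3\nu+3)$. The substitutions
$y_i\mapsto\pm z$ annihilate $g$, and they preserve $I(3\nu+3)$ because
$\nu(y_i)\geq\nu(z)$. Hence $(\rho_0\pm\rho_1z)^3\in I(3\nu+3)$, and so
$\rho_0\pm\rho_1z\in I(\nu+1)$ for both signs. Thus $\rho_0$ and
$\rho_1z$ lie in $I(\nu+1)$, which yields $\rho_0,\rho_1\in I(\nu)$.

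For the rest of the proof we work in $A$. Let $B$ be the subalgebra
generated by the variables other than the $y_i$, and write
$\nu(y_i)=2q_i$. In the polynomial ring $B[y_1,\dots,y_r]$ we have
$g_i^{q_i}=z^{2q_i}-y_i^{2q_i}=-y_i^{2q_i}$. Therefore
$A=B[y_1,\dots,y_r]/(g_1^{q_1},\dots,g_r^{q_r})$ is a free $B$-module
with the homogeneous basis
$$
\prod_{i=1}^r g_i^{n_i}y_i^{\delta_i},\qquad
0\leq n_i<q_i,\quad \delta_i\in\{0,1\}.
$$
The ideal $g_iA$ is spanned by the basis elements with $n_i>0$, hence
$\bigcap_i g_iA=gA$. So $a=g\alpha$ and $b=g(\pi-\alpha)$ for some form
$\alpha$ of degree $m$, and $g^2\alpha(\pi-\alpha)=0$.

The annihilator of $g^2$ is spanned over $B$ by the basis elements with
$n_i\geq q_i-2$ for some $i$. Their degree is at least
$2q_i-4>2m$, therefore $\alpha(\pi-\alpha)=0$.

Finally write $A=D[z]/(z^{\nu(z)})$, where $D$ is generated by the
variables other than $z$. Since $2m<\nu(z)$, the equality
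$\alpha(\pi-\alpha)=0$ holds in $D[z]$. The coefficients of $z^m$ in
$\alpha$ and $\pi-\alpha$ belong to $\F_3$ and add up to $1$. So one of
these two polynomials in $z$ has an invertible leading coefficient and
is not a zero divisor. Then the other one is zero.
\end{proof}

From now on we fix
$$
\nu_j=2\cdot 3^j\qquad\text{and}\qquad d_j=3\nu_j+3\qquad (j\geq 1).
$$

\begin{lemma}\label{nonzero}
Let $n\leq\ell$ and put
$\eps_i=x_i\prod_{h\leq\ell,\,h\neq i}(x_i^2-x_h^2)$ for $i\leq n$. Then
$(\eps_1\cdots\eps_n)^2$ does not belong to the ideal
$(x_1^{\nu_1},x_2^{\nu_2},\dots)$ of $\F_3[x_1,x_2,\dots]$.
\end{lemma}
\begin{proof}
In the lexicographic order with $x_\ell>\dots>x_1$ the leading monomial
of $\eps_i$ is $x_i^{2i-1}x_{i+1}^2\cdots x_\ell^2$. So the exponent of
$x_h$ in the leading monomial of $(\eps_1\cdots\eps_n)^2$ is $8h-6$ for
$h\leq n$, and $4n$ for $n<h\leq\ell$. In both cases it is less than
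$2\cdot 3^h$.
\end{proof}

\section{The ring}

A zigzag over a $k$-algebra is \emph{framed}, if each $V_j$ is given as
the image of a specified idempotent matrix of size $2d_j$, and each
$W_j$ as the image of a specified idempotent matrix of size $4d_{j+1}$.

\begin{prop}\label{ring}
There is a $k$-algebra $R$ with a framed zigzag such that every framed
zigzag over a $k$-algebra $S$ is obtained from it along a unique
homomorphism $R\to S$. The algebra $R$ is admissible. It is a coherent
unique factorization domain, and every finitely presented $R$-module
has finite projective dimension.
\end{prop}
\begin{proof}
For $0<r<d$, idempotent $d\times d$ matrices of rank $r$ form an affine
variety, which is a torsor under a vector bundle over the Grassmannian
$\Gr(r,d)$. Such matrices together with an orientation of the image
form a geometrically integral affine variety $G(r,d)$. It is the
complement of the zero section in the pull-back of the determinant of
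the tautological bundle.

Let $Y_n=\Spec R_n$ represent the part of a framed zigzag consisting of
the $V_i$ with $i\leq n$, the $W_j,\theta_j$ with $j<n$, and the
$u_j,v_j$ with $j<n-1$. Thus $Y_1=G(2,2d_1)$, and $Y_{n+1}$ is obtained
from $Y_n$ in three steps, each of which gives an affine scheme. First
multiply by $G(2,2d_{n+1})\times G(4,4d_{n+1})$. Next pass to the vector
bundle of all maps $\theta_n$. Finally, if $n\geq 2$, adjoin a solution
of $u_{n-1}s_{n-1}+v_{n-1}s_n=1$.

The last step gives a torsor under a line bundle over the open set
where $s_{n-1}$ and $s_n$ do not both vanish. This set meets every
fibre over $Y_n$, since it contains the points where $\theta_n$ is
invertible. Hence $Y_{n+1}\to Y_n$ is smooth and surjective, with
geometrically integral fibres. So every $Y_n$ is a variety, and
$R=\bigcup_n R_n$ is admissible and has the required universal
property.

For a variety $Y$, the group $\Pic(Y\times\Gr(r,d))$ is generated by
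$\Pic Y$ and the determinant of the tautological bundle. Passing to a
torsor under a vector bundle or to an open subset is surjective on
Picard groups, and this determinant is trivial on $G(r,d)$. By
induction $\Pic Y_n=0$, so the regular ring $R_n$ is a unique
factorization domain.

If $f$ is a prime element of $R_n$, then $R_{n+1}/fR_{n+1}$ is
faithfully flat over $R_n/fR_n$. Therefore it embeds in its generic
fibre, which is a domain. Thus $f$ is prime in all later $R_m$, hence
in $R$. It follows that every nonzero non-unit of $R$ is a product of
prime elements.

The remaining claims hold because $R$ is flat over each of the regular
noetherian rings $R_n$, and every finite matrix over $R$ is defined
over some $R_n$.
\end{proof}

\section{Indecomposability}

In this section $R$ is the ring of Proposition~\ref{ring}, $P$ is the
module of its universal zigzag, and $e$ is an idempotent endomorphism
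of $P$. By universality, $e$ induces an idempotent endomorphism of the
module of every framed zigzag, compatibly with extension of scalars.
All test pairs will refer to these idempotents.

Let $S=T(d_1)\otimes_k T(d_2)\otimes_k\cdots$, let $p_j$ be the generic
matrix of the $j$th factor, and put $L_j=\im p_j$ and $x_j=c_1(L_j)$.
By (\ref{chow}), $\Ch(S)=\F_3[x_1,x_2,\dots]/(x_1^{d_1},x_2^{d_2},\dots)$.
Let $J$ be the ideal of $\Ch(S)$ generated by all $x_j^{\nu_j}$.

The \emph{standard} framed zigzag over $S$ is given by
\begin{align*}
V_j&=L_j\oplus L_j^{-1}=\im\diag(p_j,p_j^{\top}),\\
W_j&=V_j\oplus V_{j+1}=\im\diag(p_j,p_j^{\top},p_{j+1},p_{j+1}^{\top}),
\end{align*}
with the canonical orientations, $\theta_j=1$ and $(u_j,v_j)=(1,0)$. In
the second line $p_j$ is bordered by zeros to size $d_{j+1}$. This
zigzag defines a homomorphism $R\to S$, and
$P\otimes_R S=\bigoplus_j(L_j\oplus L_j^{-1})$.

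Fix $n\geq 2$. Since $P_n$ is finitely generated, we may choose
$\ell>n$ such that $e(\im\iota_n)\seq\im\iota_\ell$. Let
$N=L_i^{\pm1}$, where $i\leq n$, and let $C$ be the sum of the other
$2\ell-1$ summands $L_h^{\pm1}$, $h\leq\ell$. Then $(N,C)$ is a test
pair. Since $-2=1$ in $\F_3$, Lemma~\ref{class} gives
\begin{equation}\label{sum}
a_0(L_i^{\pm1})+a_1(L_i^{\pm1})=\pm\eps_i,
\end{equation}
with $\eps_i$ as in Lemma~\ref{nonzero}.

The next proposition is the place where we use that $e$ is defined
over $R$, and not only over $S$.

\begin{prop}\label{link}
For every $j<n$ there is $\tau_j\in\{0,1\}$ such that
$a_{1-\tau_j}(N)\in J$ for all four modules
$N=L_j^{\pm1},L_{j+1}^{\pm1}$.
\end{prop}
\begin{proof}
We consider framed zigzags over $S$-algebras which differ from the
standard one only in $W_j$, $\theta_j$ and $(u_j,v_j)$. For $j>1$ the
equation $u_{j-1}s_{j-1}+v_{j-1}s_j=1$ is not affected, because
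$v_{j-1}=0$. By Lemma~\ref{split} with $\Lambda=\{j\}$, the module of
such a zigzag is $W_j\oplus\bigoplus_{i\neq j,j+1}V_i$. The image of
$P_n$ contains $W_j$, and the image of $P_\ell$ is $W_j\oplus V$, where
$V$ is the sum of the $V_i$ with $i\leq\ell$ and $i\neq j,j+1$. So every
decomposition $W_j=N\oplus N'$ with $N$ of rank $1$ gives a test pair
$(N,N'\oplus V)$.

Let $N$ be one of the four modules in the statement, and let $N'$ be
the sum of the other three. Over $S[t]$ take the standard $W_j$, with
$\theta_j=t$ and $(u_j,v_j)=(1,1-t^4)$. This is a zigzag, since
$s_j=t^4$ and $s_{j+1}=1$. At $t=1$ we get the standard zigzag and the
original test pair. Let $\mathcal Z$ be the zigzag obtained at $t=0$.
By Lemma~\ref{class}(3), the classes of $N$ computed in $\mathcal Z$ are
still $a_0(N)$ and $a_1(N)$.

For $\gamma\in\GL_{4d_{j+1}}(k)$, let $\mathcal Z^\gamma$ be obtained
from $\mathcal Z$ by conjugating the matrix of $W_j$ by $\gamma$ and
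transporting the orientation, with $\theta_j$ still equal to $0$. The
same definition makes sense for the generic matrix $\gamma$. So, by
Lemma~\ref{class}(3) again,
\begin{equation}\label{gamma}
\text{the classes of $\gamma N$ computed in $\mathcal Z^\gamma$ are
$a_0(N)$ and $a_1(N)$,}
\end{equation}
where $\gamma N'$ is used as the complement.

Now put $S'=S\otimes_k T(d_{j+1})\otimes_k T(d_{j+1})$. Let $q$, $q'$ be
the generic matrices of the two new factors, let $M$, $M'$ be their
images, and put $z=c_1(M)$, $w=c_1(M')$. Let $\mathcal Z'$ be the zigzag
over $S'$ with
$$
W_j=M\oplus M^{-1}\oplus M'\oplus (M')^{-1}
=\im\diag(q,q^{\top},q',(q')^{\top}),
$$
canonically oriented, and with $\theta_j=0$ and $(u_j,v_j)=(1,1)$. The
classes $a_0(M)$ and $a_1(M)$ have degree $2\ell-1$. Their product is
zero, and their sum is $\pi g$, where
$$
\pi=z(z^2-w^2)\prod_{i<j}(z^2-x_i^2),\qquad
g=\prod_{i=j+2}^{\ell}(z^2-x_i^2).
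$$
Put $\nu(x_i)=\nu_i$ and $\nu(z)=\nu(w)=\nu_{j+1}$. By (\ref{chow}),
$\Ch(S')=\F_3[z,w,x_1,x_2,\dots]/I(3\nu+3)$. The degree of $\pi$ is
$m=2j+1$, and $\nu(z)=2\cdot3^{j+1}>4j+6=2m+4$. Thus Lemma~\ref{rigid}
applies, with $x_{j+2},\dots,x_\ell$ as the $y_i$. It gives
$\tau_j\in\{0,1\}$ such that $a_{1-\tau_j}(M)$ lies in the image of
$I(\nu)$. Note that $\tau_j$ has been chosen without reference to $N$.

Define a homomorphism of $S$-algebras $\mu\colon S'\to S$ as follows.
Send $q$ to that one of the blocks
$p_j,p_j^{\top},p_{j+1},p_{j+1}^{\top}$ whose image is $N$. Send $q'$ to
$p_{j+1}$ if $N=L_j^{\pm1}$, and to $p_j$ otherwise. Then $\mu$ takes
$\mathcal Z'$ to $\mathcal Z^\gamma$, where $\gamma$ permutes the four
blocks and, if the orientation requires it, multiplies one of them by
$-1$. Moreover, $\mu$ takes $M$ and its complement in $W_j$ to
$\gamma N$ and $\gamma N'$. By Lemma~\ref{class}(2) and (\ref{gamma}),
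it takes $a_{1-\tau_j}(M)$ to $a_{1-\tau_j}(N)$.

On Chow rings $\mu$ fixes every $x_i$ and sends each of $z$, $w$ to
$\pm x_j$ or $\pm x_{j+1}$. Since $\nu_j\leq\nu_{j+1}$, it maps the
image of $I(\nu)$ into $J$. Hence $a_{1-\tau_j}(N)\in J$.
\end{proof}

We can now prove our main result.

\begin{theorem}\label{main}
For every field $k$ there is a $k$-algebra $R$ with the following
properties:

1) $R$ is a coherent unique factorization domain, and is the union of a
chain of smooth finitely generated $k$-algebras;

2) every finitely presented $R$-module has finite projective dimension;

3) there is a countably generated projective $R$-module $P$ of infinite
rank which is indecomposable.
\end{theorem}
\begin{proof}
Take $R$ and $P$ as above. By Propositions~\ref{proj} and~\ref{ring},
only indecomposability remains to be shown. Suppose that $e\neq 0,1$ is
an idempotent endomorphism of $P$.

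Since $R$ is a domain, $eP$ and $(1-e)P$ have nonzero rank at every
prime. Consider the set of primes $\fp$ at which both
$e\iota_n\otimes k(\fp)$ and $(1-e)\iota_n\otimes k(\fp)$ are nonzero.
It is open, as one sees by embedding $P$ as a direct summand in a free
module. These sets increase with $n$ and cover $\Spec R$, so one of
them, with $n\geq2$, is all of $\Spec R$. We apply the preceding
construction with this $n$.

By Lemma~\ref{nonzero}, no $\eps_i$ belongs to $J$. So, by (\ref{sum}),
the classes $a_0(L_i)$ and $a_1(L_i)$ cannot both lie in $J$. Taking
$i=j+1$ we see that $\tau_j=\tau_{j+1}$ whenever $j+1<n$. Let $\tau$ be
the common value of the $\tau_j$. By (\ref{sum}) and
Proposition~\ref{link},
$$
\prod_{i=1}^n a_\tau(L_i)\,a_\tau(L_i^{-1})\equiv
\pm(\eps_1\cdots\eps_n)^2\pmod J,
$$
and this is nonzero by Lemma~\ref{nonzero}.

By Lemma~\ref{class}(4), there is a prime of $S$ at which $e-\tau$
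vanishes on $V_1\oplus\dots\oplus V_n$, that is, on the image of $P_n$.
If $\fp$ is the preimage of this prime in $R$, then
$(e-\tau)\iota_n\otimes k(\fp)=0$. This contradicts the choice of $n$.
\end{proof}

\begin{cor}\label{cor}
The module $P$ has no nonzero finitely generated direct summands,
although $P^{(\omega)}$ is free. Thus the free $R$-module of countably
infinite rank is a direct sum of indecomposable modules of infinite
rank.
\end{cor}
\begin{proof}
The first claim is immediate from Theorem~\ref{main}. Since $P$ has
nonzero rank at every prime, its trace is $R$, so $R$ is a direct
summand of some $P^m$. Hence $R^{(\omega)}$ is a direct summand of
$P^{(\omega)}$, and Fact~\ref{Eil} applies.
\end{proof}

\section{Krull dimension}

The ring $R$ has infinite Krull dimension, and we finish by showing
that this cannot be avoided. We use Heitmann's non-noetherian version
of Serre's splitting theorem \cite{Hei}, in the matrix form given by
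Coquand, Lombardi and Quitt\'e.

\begin{fact}\cite{CLQ}\label{Hei}
Let $S$ be a ring of Krull dimension at most $d$, and let $A$ be a
finite matrix over $S$ whose minors of order $d+1$ generate the unit
ideal. Then some linear combination of the columns of $A$ is
unimodular.
\end{fact}

The following consequence may be known to specialists.

\begin{prop}\label{finite}
Over a domain $S$ of finite Krull dimension $d$, every projective module
$Q$ is finitely generated or free.
\end{prop}
\begin{proof}
Suppose that $Q$ is not finitely generated, so that its rank is
infinite. Grouping the summands given by Fact~\ref{Kap}, we may assume
that $Q$ is countably generated. Then $Q\seq S^{(\omega)}$ is the image
of a column-finite idempotent matrix.

After deleting the first $m$ rows this matrix still has infinite rank
at every prime. So finitely many of its remaining minors of order $d+1$
generate the unit ideal. By Fact~\ref{Hei}, there are $y\in Q$ and a
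finite linear combination $\psi$ of the coordinates with indices
greater than $m$ such that $\psi(y)=1$.

Choose such pairs $(y_n,\psi_n)$ by induction, each time taking
$m\geq n$ so large that $y_1,\dots,y_{n-1}$ are supported in the first
$m$ coordinates. Every element of $Q$ is annihilated by almost all
$\psi_n$, so the $\psi_n$ define a map $Q\to S^{(\omega)}$. The image of
$y_n$ has $1$ in place $n$ and zeros after it, hence this map is onto.
It splits, and $Q$ is free by Fact~\ref{Eil}.
\end{proof}

Our proof of Theorem~\ref{main} depends on Chern classes of finitely
generated projective modules. We do not know whether such modules are
really needed.

\begin{prob}
Is there a domain over which all finitely generated projective modules
are free, but which has an indecomposable projective module of infinite
rank?
\end{prob}

\end{document}
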